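# The mean-field limit for Coulomb fermions and the exchange correction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ fermions in $\mathbb R^3$ with the exact Coulomb or gravitational interaction, in the mean-field regime $\hbar\sim N^{-1/3}$, on arbitrary finite time intervals. We derive the Vlasov–Poisson equation for general initial states. For Slater determinants we obtain trace-norm convergence to Hartree–Fock dynamics, with no assumption on the Hartree–Fock solution. For smooth quasi-free states we prove that Hartree–Fock theory predicts semiclassical observables with error $O(N^{-1}\log N)$, while the error of Hartree theory is in general of exact order $N^{-2/3}$. This confirms a prediction of Elgart, Erdős, Schlein and Yau.

## 1. Introduction and results

Fix $\lambda\in\mathbb R$ and consider fermions with Hamiltonian
$$H=\sum_j\frac{p_j^2}{2}+\frac1N\sum_{i<j}V(x_i-x_j),\qquad V(x)=\frac{\lambda}{|x|},\quad p=-i\hbar\nabla,\quad N=(2\pi\hbar)^{-3}.$$
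Up to a rescaling of time and $\lambda$, this is the scaling of [EESY]. Let $\Gamma_t=e^{-itH/\hbar}\Gamma_0e^{itH/\hbar}$. Its one-particle density matrix $\gamma_t$ is normalized so that its trace is the particle number; thus $0\le\gamma_t\le1$.

The Hartree–Fock equation is
$$i\hbar\partial_t\omega=[p^2/2+F(\omega),\omega],\qquad F(\omega)=V*\rho_\omega-X_\omega,$$
where $\rho_\omega(x)=N^{-1}\omega(x,x)$ and $X_\omega(x,y)=N^{-1}V(x-y)\omega(x,y)$. The Hartree equation omits the exchange term $X_\omega$. We write $\omega_t^{\rm HF}$ and $\omega_t^{\rm H}$ for the solutions with initial value $\gamma_0$. They are global for data of finite kinetic energy [BDF].

The Vlasov–Poisson equation is
$$\partial_tf+v\cdot\nabla_xf+E_f\cdot\nabla_vf=0,\qquad E_f=-\nabla\Phi_f,\quad \Phi_f=V*\textstyle\int f\,dv.$$
For bounded, compactly supported $f_0\ge0$, it has a unique global solution whose support is bounded on bounded time intervals. This solution is smooth if $f_0$ is smooth [Pf, LP, Lo].

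We write $z=(x,v)$ and $\{a,b\}=\nabla_va\cdot\nabla_xb-\nabla_xa\cdot\nabla_vb$. Weyl quantization is denoted by $\operatorname{Op}$, so that $\operatorname{tr}\operatorname{Op}(a)\operatorname{Op}(b)=N\int ab$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$. Throughout, $m$ is a sufficiently large absolute integer.

### Previous results

For regular potentials, the Vlasov limit is due to Narnhofer and Sewell [NS] and Spohn [Sp]. Elgart, Erdős, Schlein and Yau [EESY] proved that Hartree theory has error $O(1/N)$ for analytic potentials and short times. They predicted that, for the Coulomb potential, the corrections of order $\hbar^2$ consist exactly of the semiclassical correction to Hartree theory and the exchange term. Arbitrary times were reached for regular potentials in [BPS] (Slater determinants) and [BJPSS] (mixed states).

For singular potentials, the best results known to me are the following.

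- Porta, Rademacher, Saffirio and Schlein [PRSS] treat Slater determinants with Coulomb interaction. They assume a commutator bound on the Hartree–Fock solution, which they verify only for translation-invariant states.
- Chong, Lafleche and Saffirio [CLS] reach times of order one for mixed states and potentials $|x|^{-a}$ with $a<1/2$. For Coulomb they need a cutoff or a time interval that shrinks to zero. They list the derivation of Vlasov–Poisson as open.
- Chen, Lee and Liew [CLL] use an $N$-dependent cutoff. Golse and Paul [GP] treat monokinetic limits, which the Pauli principle excludes here.

The one-body limit from Hartree–Fock to Vlasov–Poisson is understood [LS]. For classical particles, the two-dimensional Coulomb case was recently settled by Duerinckx and Jabin [DJ].

### New results

For a state $\Gamma_0$ on $\bigwedge^NL^2(\mathbb R^3)$, define
$$d_N(t)^2=\sup_{\|a\|_{C^m}\le1}\operatorname{Tr}\Gamma_t\Big(\frac1N\sum_j\operatorname{Op}(a)_j-\int af_t\Big)^2,$$
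where $a$ is real and smooth. If $d_N(t)\to0$, every $k$-particle Wigner function converges weakly to $f_t^{\otimes k}$.

**Theorem 1.** *Let $0\le f_0\le1$ have compact support and integral one, and let $T>0$. There are $C,\theta>0$, depending only on $f_0,T,\lambda$, with the following properties.*

*(a) For every $N$ and every fermionic $N$-particle state $\Gamma_0$,*
$$\sup_{0\le t\le T}d_N(t)\le C\big(d_N(0)+N^{-1}\big)^\theta .$$

*(b) Suppose that $f_0=1_D$, that the $\Gamma_0$ are Slater determinants with $H^1$ orbitals, and that $N^{-1}\operatorname{tr}\operatorname{Op}(a)\gamma_0\to\int af_0$ for all $a\in C_c^\infty$. Then $d_N(0)\to0$ and*
$$\sup_{0\le t\le T}N^{-1}\|\gamma_t-\omega_t^{\rm HF}\|_1\to0 .$$
*If $D$ has finite perimeter, this quantity is at most $C(d_N(0)+N^{-1})^\theta$.*

By Weyl's law, (b) applies to the ground state of free fermions in a smooth confining trap, released at time zero.

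For the second theorem, let $\mathcal S$ denote the families $\operatorname{Op}(a_\hbar)$ with $a_\hbar$ bounded in Schwartz space. As in [BJPSS, CLS], $H$ now acts on Fock space, and $\Gamma_0$ is the gauge-invariant quasi-free state with one-particle density matrix $\gamma_0$. We assume
$$\gamma_0=\mathsf s^2=1-\mathsf c^2,\qquad \mathsf s,\ 1-\mathsf c\in\mathcal S,\qquad \gamma_0\in\operatorname{Op}(f_0+\hbar^2f_0^{\rm sc})+\hbar^3\mathcal S,\tag{A}$$
where $\mathsf s,\mathsf c$ are commuting self-adjoint operators and $f_0,f_0^{\rm sc}\in C_c^\infty(\mathbb R^6)$. By the semiclassical functional calculus, (A) holds for $\gamma_0=\sin^2\operatorname{Op}(\vartheta)$ with any real $\vartheta\in C_c^\infty$.

Set
$$Lg=\partial_tg+v\cdot\nabla_xg+E_f\cdot\nabla_vg+E_g\cdot\nabla_vf,\qquad \xi_f(x,v)=4\pi\lambda\int\frac{f(x,u)}{|v-u|^2}\,du .$$
Define $f^{\rm sc}$ and $f^{\rm ex}$, with initial values $f_0^{\rm sc}$ and $0$, by
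$$Lf^{\rm sc}=-\tfrac1{24}\nabla_x^3\Phi_f:\nabla_v^3f,\qquad Lf^{\rm ex}=\{\xi_f,f\}.$$
Iteration along characteristics gives smooth, compactly supported solutions.

**Theorem 2.** *Assume (A) and let $T>0$. Uniformly for $N\ge2$, $0\le t\le T$ and $\|a\|_{C^m}\le1$,*
$$\big|N^{-1}\operatorname{tr}\operatorname{Op}(a)(\gamma_t-\omega_t^{\rm HF})\big|\le C\frac{\log N}{N},\tag{1.1}$$
$$\|\gamma_t-\omega_t^{\rm HF}\|_2\le C\sqrt{\log N},\qquad \|\gamma_t-\omega_t^{\rm HF}\|_1\le C\sqrt{N\log N}.\tag{1.2}$$
*Moreover,*
$$\begin{aligned}N^{-1}\operatorname{tr}\operatorname{Op}(a)\gamma_t&=\int a\,(f_t+\hbar^2f_t^{\rm sc}+\hbar^2f_t^{\rm ex})+O(N^{-1}\log N),\\ N^{-1}\operatorname{tr}\operatorname{Op}(a)\omega_t^{\rm H}&=\int a\,(f_t+\hbar^2f_t^{\rm sc})+O(N^{-1}).\end{aligned}\tag{1.3}$$

The correction $f_t^{\rm ex}=t\{\xi_{f_0},f_0\}+O(t^2)$ is nonzero in general. For example, if $\lambda\ne0$ and $0\ne f_0=\alpha(x)\beta(v)$, then $\xi_{f_0}=\alpha(x)\tilde\beta(v)$ with $\tilde\beta$ nowhere zero, and
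$$\{\xi_{f_0},f_0\}=-\alpha\tilde\beta^2\,\nabla\alpha\cdot\nabla(\beta/\tilde\beta)\not\equiv0.$$
So Hartree–Fock theory is strictly more accurate than Hartree theory.

I do not prove the rates of Theorem 2 for Slater determinants. Nor do I prove that the logarithm is necessary, although $N^{-1}\log N$ is the formal size of the Landau collision term.

### Methods

Theorem 1 uses the Pauli principle twice. It makes the short-range force small in operator norm, and it yields an $H^{-1}$ stability estimate in phase space. The latter follows Yudovich's argument [Yu]. Comparing generators on functionals of the empirical measure is in the spirit of [MM].

Theorem 2 uses the purification and fluctuation dynamics of [BJPSS]. The kernel that creates excitations has squared norm of order $\hbar^{-1}$. The new observation is that dispersion reduces the squared norm of its time integral to $O(\log N)$. A modified number operator then shows that only $O(\log N)$ excitations are created.

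## 2. Preliminaries

Constants in $\lesssim$ do not depend on $N$, which we may assume to be large. Let $\mathcal B$ denote the families $\operatorname{Op}(a_\hbar)$ with $a_\hbar$ bounded in $C_b^\infty$. Membership in $\mathcal S$ or $\mathcal B$ is always uniform in $t\in[0,T]$.

We use the standard Weyl calculus [Zw]. Elements of $\mathcal B$ are uniformly bounded operators. The class $\mathcal S$ is an ideal in $\mathcal B$ and is stable under multiplication by polynomials in $p$. In either class,
$$\tfrac i\hbar[\operatorname{Op}a,\operatorname{Op}b]=\operatorname{Op}\{a,b\}+O(\hbar^2).$$
Every $A\in\mathcal S$ has $\|A\|_1\lesssim N$ and a kernel $\hbar^{-3}\alpha(x,(x-y)/\hbar)$ with $\alpha$ bounded in Schwartz space. Each estimate below uses only a fixed number of derivatives of the test symbols.

Taking the Fourier transform of $V$ gives, for Schwartz $a$,
$$F(\operatorname{Op}a)=\Phi_a-\hbar^2\operatorname{Op}(\xi_a)\in\mathcal B.\tag{2.1}$$

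Let $V_r=(1-\zeta(x/r))V$, where $\zeta\in C_c^\infty$ is radial and equals one near the origin. Then
$$|\partial^\alpha V_r|\lesssim(|x|+r)^{-1-|\alpha|},\qquad \|V-V_r\|_{L^2}+\|\nabla(V-V_r)\|_{L^{6/5}}\lesssim r^{1/2}.\tag{2.2}$$

The first part of the next lemma is a variant of a commutator estimate in [LS].

**Lemma 2.1.** *For $A\in\mathcal S$, a multiplication operator $W$ and a trace-class operator $\delta$:*

1. $\|[W,A]\|_1\lesssim N\hbar\|\nabla W\|_{L^q}$ *for* $q\in\{6/5,\infty\}$;
2. $\|WA\|_2\lesssim N^{1/2}\|W\|_{L^2+L^\infty}$;
3. $\|X_\delta A\|_1+\|AX_\delta\|_1\lesssim N^{-1/2}\|\delta\|_1$.

*Proof.* (1) Take a smooth, compactly supported partition of unity $\zeta_j(x)=\zeta_0(x/\hbar-j)$, $j\in\mathbb Z^3$. Let $B_{jk}$ be the ball with center $\hbar j$ and radius $C\hbar\langle k\rangle$. Expanding the rescaled kernel in a Fourier series gives
$$\zeta_jA\zeta_{j+k}=\sum_nc_n|\varphi_n\rangle\langle\varphi_n'|,\qquad |\varphi_n|,|\varphi_n'|\le\hbar^{-3/2}1_{B_{jk}},\quad \sum_n|c_n|\lesssim\langle k\rangle^{-10}\langle\hbar j\rangle^{-4}.$$
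In each commutator we may subtract from $W$ its mean over $B_{jk}$. The Sobolev–Poincaré inequality then gives
$$\|[W,A]\|_1\lesssim\hbar^{-3/2}\sum_{j,k}\langle k\rangle^{-10}\langle\hbar j\rangle^{-4}\|\nabla W\|_{L^{6/5}(B_{jk})}.$$
By Hölder's inequality this is $\lesssim\hbar^{-2}\|\nabla W\|_{L^q}$ for both values of $q$.

(2) Use $\int|A(x,y)|^2dy\lesssim N\langle x\rangle^{-4}$.

(3) It suffices to take $\delta=|\varphi\rangle\langle\varphi'|$ with unit vectors. Then $X_\delta=N^{-1}\varphi\,(V*)\,\overline{\varphi'}$. Split $V=V'+V''\in L^2+L^\infty$. For $V'$, use $\|\varphi(V'*)\|_2=\|V'\|_{L^2}$ and apply (2) to $\overline{\varphi'}A$. For $V''$, use $\|\varphi(V''*)\overline{\varphi'}\|_2\le\|V''\|_{L^\infty}$ and $\|A\|_2\lesssim N^{1/2}$. Take adjoints for $AX_\delta$. ∎

## 3. Proof of Theorem 1

Let $\mathcal P=\{g:0\le g\le3,\ \int_{\mathbb R^6}g=1\}$. For $b\in C_b^\infty(\mathbb R^{6k})$, put $\langle b\rangle_t=\operatorname{Tr}\Gamma_t\operatorname{Op}(b)_{1,\dots,k}$. We begin with a Pauli principle for empirical measures; compare [GR].

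**Lemma 3.1.** *For each $t$ there is a random $g\in\mathcal P$ such that, for $k\le3$,*
$$\Big|\langle b\rangle_t-\mathbb E\int b\,g^{\otimes k}\Big|\lesssim N^{-1/12}\|b\|_{C^m}.$$

*Proof.* Let $\varphi_z$ be the Gaussian coherent states, so that $N\int|\varphi_z\rangle\langle\varphi_z|\,dz=1$. Sample $z_1,\dots,z_N$ from the Husimi density of $\Gamma_t$. Weyl and anti-Wick quantization differ by $O(\hbar\|b\|_{C^m})$. Hence the estimate holds with the empirical measure in place of $g$.

The $j$-point correlation function of the sample is
$$\varrho_j=N^j\operatorname{Tr}\Gamma_t\,a^*(\varphi_{z_1})\cdots a^*(\varphi_{z_j})a(\varphi_{z_j})\cdots a(\varphi_{z_1})\le N^{j-1}\varrho_1(z_1),$$
because $\|a(\varphi_z)\|=1$. Partition $\mathbb R^6$ into cubes of side $N^{-1/12}$, and put $\nu=N^{1/2}$. The number $n_\Box$ of points in a cube satisfies
$$\mathbb E\,n_\Box(n_\Box-1)\cdots(n_\Box-j+1)\le\nu^{j-1}\mathbb E\,n_\Box .$$
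Taking $j=\lfloor\nu\rfloor$ and summing over cubes gives $\mathbb P(\max n_\Box>3\nu)\le N2^{-j}$.

Outside this event set $g=\sum n_\Box1_\Box/\nu$. On the event, take any fixed element of $\mathcal P$. Spreading each point over its cube costs $O(N^{-1/12}\|b\|_{C^1})$. ∎

The derivative of $\int b\,g^{\otimes k}$ along the Vlasov–Poisson vector field is
$$\mathcal V_b(g)=\sum_{j=1}^k\int\big(v_j\cdot\nabla_{x_j}b+E_g(x_j)\cdot\nabla_{v_j}b\big)g^{\otimes k}.$$

**Lemma 3.2.** *There is $c>0$ such that, for $k\le2$ and $b$ supported in a fixed ball,*
$$\tfrac{d}{dt}\langle b\rangle_t=\mathbb E\,\mathcal V_b(g)+O(N^{-c}\|b\|_{C^m}).$$

*Proof.* We treat $k=2$; the case $k=1$ is simpler. By a Fourier expansion we may take $b=a\otimes a'$ with $a,a'\in C_c^\infty$. Let $A,A'$ be their quantizations.

The operator $A_1A_2'$ preserves $H^2$, and Hardy's inequality gives $\|V_{1j}A_1\|\lesssim\hbar^{-1}$. So its commutator with $H$ is bounded, and we may differentiate for any state. The kinetic commutator is exactly the transport term. The pair $(1,2)$ contributes $O(\hbar)$.

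The remaining pairs give
$$\frac{i(N-2)}{N\hbar}\operatorname{Tr}\Gamma_t[V_{13},A_1]A_2'$$
and the same term with $A,A'$ exchanged. By symmetry, the contribution of $W=V-V_r$ equals
$$\frac{i}{N\hbar}\operatorname{Tr}\Gamma_t\,A_2'\sum_{j\ne2,3}[W(x_j-x_3),A_j].$$
On antisymmetric functions, $\|\sum_jB_j\|\le\|B\|_1$. Apply this with $x_3$ fixed. By Lemma 2.1(1) and (2.2), the contribution is $O(r^{1/2})$.

The contribution of $V_r$ is
$$\big\langle-\nabla V_r(x_1-x_3)\cdot\nabla_va(z_1)\,a'(z_2)\big\rangle_t+O(\hbar r^{-C}),$$
and Lemma 3.1 applies to it. In the resulting classical expression, removing the cutoff costs $O(r)$, since $g\le3$ and $\|\nabla W\|_{L^1}\lesssim r$. Take $r$ to be a small negative power of $N$. ∎

### The stability functional

Choose $R$ so that $f_t$ is supported in $\{|z|\le R\}$ for $t\le T$. Let $\beta=(v,E_f)$. Take a smooth nonincreasing function $\zeta$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$, and put $\zeta_t(z)=\zeta(e^{-C_0t}|z|/R)$. Since $E_f$ is bounded, for large $C_0$ we have
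$$\zeta_t^\bullet:=(\partial_t+\beta\cdot\nabla)\zeta_t\ge0,\qquad |\zeta_t^\bullet|^2+|\nabla\zeta_t|^2\lesssim1-\zeta_t.\tag{3.1}$$

Let $G$ be the kernel of $(1-\Delta)^{-1}$ on $\mathbb R^6$. For $g\in\mathcal P$, set
$$w=\zeta_tg-f_t,\qquad u=G*w,\qquad \mathcal E(t,g)=\int wu+\int(1-\zeta_t)g .$$
The first term is $\|w\|_{H^{-1}}^2=\|u\|_{H^1}^2$. The total derivative of $\mathcal E$ along the Vlasov–Poisson vector field is
$$\mathcal E'=2\int w\,\beta\cdot\nabla u+\int(2u-1)g\,\zeta_t^\bullet+\int(E_g-E_f)\cdot j,\qquad j=g\nabla_v(2\zeta_tu-\zeta_t).$$
We take this formula as the definition of $\mathcal E'$.

**Lemma 3.3.** *For all $g\in\mathcal P$ and $q\ge2$, we have $\mathcal E'\le Cq\,\mathcal E^{1-1/q}$.*

*Proof.* The function $w$ is bounded and supported in a fixed ball. Hence $|u|+|\nabla u|\lesssim e^{-|z|/2}$ and $\mathcal E\lesssim1$.

Since $w=u-\Delta u$ and $\operatorname{div}\beta=0$, the first term equals $2\int\partial_iu\,\partial_i\beta_k\,\partial_ku$. The Calderón–Zygmund bound $\|\nabla E_f\|_{L^q}\lesssim q$ and Hölder's inequality bound it by $Cq\,\mathcal E^{1-1/q}$.

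The second term is at most $C\mathcal E$, by (3.1) and Cauchy–Schwarz.

For the third term, $j$ has bounded support, $\|j\|_{L^\infty}\lesssim1$, and $\|j\|_{L^2}^2\lesssim\mathcal E$ by (3.1). Write $E_g-E_f=E_w+E_{(1-\zeta_t)g}$. Because $w$ has bounded support and $\dot H^1(\mathbb R^3)\subset L^6$, duality gives $\|E_w\|_{L^2}\lesssim\|w\|_{H^{-1}}$. On a fixed ball, the $L^1$ norm of $E_{(1-\zeta_t)g}$ is $\lesssim\int(1-\zeta_t)g$. So this term is also at most $C\mathcal E$. ∎

*Proof of Theorem 1(a).* Mollify $G$ at scale $s$ with an even mollifier. Since $\|G-G_s\|_{W^{1,1}}\lesssim s^{1/2}$, this changes $\mathcal E$ and $\mathcal E'$ by $O(s^{1/2})$, uniformly on $\mathcal P$. The mollified functional is $\int b_2g^{\otimes2}+\int b_1g+b_0$, where
$$b_2=\zeta_t(z)\zeta_t(z')G_s(z-z'),\qquad b_1=-\zeta_t(1+2G_s*f_t),\qquad b_0=1+\int f_t\,G_s*f_t .$$
Let $y(t)=\langle b_2\rangle_t+\langle b_1\rangle_t+b_0$. Lemmas 3.1 and 3.2 give
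$$|y-\mathbb E\mathcal E|+|\dot y-\mathbb E\mathcal E'|\le\kappa:=C(s^{1/2}+s^{-C}N^{-c}).$$
The functional vanishes at $(0,f_0)$. Expanding $b_2$ in products therefore gives $|y(0)|\lesssim s^{-C}\varepsilon$, where $\varepsilon=d_N(0)+N^{-1}$.

We may assume that $\varepsilon$ is small. Take $s$ to be a small power of $\varepsilon$, and put $y_*=y+2\kappa$. Then $y_*\ge\max(\kappa,\mathbb E\mathcal E)$ and $y_*(0)\lesssim\varepsilon^{c'}$ for some $c'>0$. Lemma 3.3 and Jensen's inequality, with $q=2+|\log y_*|$, give
$$\dot y_*\lesssim y_*(2+|\log y_*|).$$
Hence $\mathbb E\mathcal E\lesssim\varepsilon^{c'e^{-CT}}$. Finally, $|\int a(g-f_t)|\lesssim\|a\|_{C^1}\mathcal E^{1/2}$, so Lemma 3.1 gives $d_N(t)^2\lesssim\mathbb E\mathcal E+N^{-1/12}$. ∎

*Proof of Theorem 1(b).* In a Slater determinant, $N^{-1}\sum A_j$ has variance at most $\|A\|^2/N$. The Husimi functions of $\gamma_0$ are probability densities converging weakly to $f_0$, so they converge in bounded-Lipschitz distance. Thus $d_N(0)\to0$.

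The proof of (a) also applies to $\omega=\omega_t^{\rm HF}$. Put $\langle b\rangle_t=N^{-k}\operatorname{tr}\operatorname{Op}(b)\omega^{\otimes k}$ and $g(z)=\langle\varphi_z,\omega\varphi_z\rangle\in\mathcal P$. Lemma 3.1 is then immediate. In Lemma 3.2, the short-range and exchange contributions are bounded, using Lemma 2.1, by
$$(N\hbar)^{-1}\big(\|[(V-V_r)*\rho_\omega,A]\|_1+\|[X_\omega,A]\|_1\big)\lesssim r^{1/2}+\hbar^{1/2}.$$
The rest is unchanged.

Let $a$ be $f_t$ mollified at scale $s$, and let $\delta$ be either $\gamma_t$ or $\omega$. Since $\operatorname{tr}\delta^2\le N=N\int f_t^2$, expanding the square gives
$$N^{-1}\|\delta-\operatorname{Op}(a)\|_2^2\le\|f_t-a\|_{L^2}^2+Cs^{-m}\varepsilon^\theta .$$
The first term on the right tends to zero with $s$, uniformly in $t$. If $D$ has finite perimeter, it is $O(s^c)$, because the characteristic flow and its inverse are Hölder continuous and preserve measure.

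Finally, $\gamma_t-\omega$ has trace zero and at most $N$ negative eigenvalues. Therefore $\|\gamma_t-\omega\|_1\le2\sqrt N\|\gamma_t-\omega\|_2$. Optimize in $s$ and decrease $\theta$. ∎

## 4. One-body dynamics

From now on we assume (A) and put $\ell=\log N$. Let $U(t,s)$ be the propagator of $h_t/\hbar$, where $h_t=p^2/2+\Phi_{f_t}$. Write $U_t=U(t,0)$ and $J=\langle p\rangle^{-10}$.

**Lemma 4.1.** *Conjugation by $U(t,s)$ preserves $\mathcal S$. Moreover, there is $\tau_0>0$ such that, for $\hbar\le\tau=|t-s|\le\tau_0$ and $B,B'\in\{1,J\}\cup\mathcal S$,*
$$|(BU(t,s)B')(x,y)|\lesssim(\hbar\tau)^{-3/2}.$$
*The bound gains a factor $\langle(x-y)/\tau\rangle^{-4}$ if $B\ne1$ or $B'\ne1$. It gains a further factor $\langle x\rangle^{-4}$ if $B\in\mathcal S$, and $\langle y\rangle^{-4}$ if $B'\in\mathcal S$.*

*Proof.* Write the kernel of the conjugated operator as $\hbar^{-3}\alpha(\frac{x+y}2,\frac{x-y}\hbar)$. Then
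$$i\partial_t\alpha=-\nabla_x\cdot\nabla_\eta\alpha+\hbar^{-1}\big(\Phi_f(x+\hbar\eta/2)-\Phi_f(x-\hbar\eta/2)\big)\alpha .$$
All derivatives of this real potential are $O(\langle\eta\rangle)$. So commuting the equation with a monomial in $x,\eta,\nabla_x,\nabla_\eta$ does not raise its degree. Gronwall's inequality in $L^2$ gives the first claim.

We next use Fujiwara's theorem [Fu]. For potentials whose derivatives of order at least two are bounded, and for $0<|t-s|\le\tau_0$, it states that
$$U(t,s)(x,y)=(2\pi i\hbar(t-s))^{-3/2}\,b(x,y)\,e^{iS(x,y)/\hbar}.$$
Here $S$ is the classical action. All derivatives of $b$, and all derivatives of order at least two of $S-|x-y|^2/(2(t-s))$, are bounded uniformly in $\hbar,t,s$. In our case the first derivatives of this difference are bounded too, because the force is bounded.

For $B\ne1$ we have
$$(BU)(x,y)=\int\alpha(x,\eta)\,U(x-\hbar\eta,y)\,d\eta,$$
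where $\alpha$ and its first four $\eta$-derivatives decay rapidly in $\eta$, and also in $x$ if $B\in\mathcal S$. The phase is $-\eta\cdot(x-y)/(t-s)$ plus a function whose $\eta$-derivatives are $O(\langle\eta\rangle)$. Four integrations by parts give the bound for $BU$. Multiplication by $B'$ averages at scale $\hbar\le\tau$ and preserves it. The remaining case follows by taking adjoints. ∎

We use two reference operators:
$$\omega_t=U_t\gamma_0U_t^*,\qquad \varpi_t=\operatorname{Op}(f_t+\hbar^2f_t^{\rm sc}+\hbar^2f_t^{\rm ex}).$$
The symbol of $\frac i\hbar[h_t,\operatorname{Op}a]$ is
$$v\cdot\nabla_xa+E_f\cdot\nabla_va+\tfrac{\hbar^2}{24}\nabla_x^3\Phi_f:\nabla_v^3a+O(\hbar^4).$$
Together with (2.1), this gives
$$\partial_t\varpi+\tfrac i\hbar[p^2/2+F(\varpi),\varpi]\in\hbar^4\mathcal S.\tag{4.1}$$

Let $\tilde f$ solve the equation for $f^{\rm sc}$ with the last term of $L$ omitted. It is smooth and compactly supported. Duhamel's formula and Lemma 4.1 give
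$$\omega_t\in\operatorname{Op}(f_t+\hbar^2\tilde f_t)+\hbar^3\mathcal S,\qquad \omega_t-\varpi_t\in\hbar^2\mathcal S,\qquad Z_t:=F(\omega_t)-\Phi_{f_t}\in\hbar^2\mathcal B.\tag{4.2}$$

**Lemma 4.2.** $\|\omega_t^{\rm HF}-\varpi_t\|_1+\|\omega_t^{\rm H}-\operatorname{Op}(f_t+\hbar^2f_t^{\rm sc})\|_1\lesssim1$.

*Proof.* We follow [LS]. The difference $\delta=\omega^{\rm HF}-\varpi$ satisfies $\|\delta_0\|_1\lesssim1$ and
$$i\hbar\partial_t\delta-[p^2/2+F(\omega^{\rm HF}),\delta]\in[F(\delta),\varpi]+\hbar^5\mathcal S .$$
The homogeneous equation preserves the trace norm. Since $\|\rho_\delta\|_{L^1}\le\|\delta\|_1/N$, Lemma 2.1 gives $\|[F(\delta),\varpi]\|_1\lesssim\hbar\|\delta\|_1$. Apply Gronwall's inequality. The Hartree case is identical. ∎

## 5. Estimates on quartic operators

We work on the fermionic Fock space over $L^2(\mathbb R^3)\otimes\mathbb C^2$, with fields $a_1,a_2$, vacuum $\Omega$ and number operator $\mathcal N$. For $n\ge1$, write $\|B\|_{(n)}=\|B\,1(\mathcal N<n)\|$.

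We call the arguments of a kernel its *legs*. A *flattening* regards the kernel as an operator from some of its legs to the others. For a normal-ordered monomial $B$ of degree $d$, the standard bound is
$$\|B\|_{(n)}\lesssim n^{d/2}\,\|\text{flattening from annihilated to created legs}\|.\tag{5.1}$$

For a kernel $\phi$ with four legs, let $[\phi]_i$ be the largest norm of a flattening with $i$ legs on one side. Thus $[\phi]_i=[\phi]_{4-i}\le[\phi]_0=\|\phi\|_{L^2}$.

Contract some legs of $\phi$ with legs of $\chi$. Consider a flattening of the result with $i$ legs of $\phi$ on the input side and $j$ legs of $\chi$ on the output side. Then
$$\text{its norm is at most }[\phi]_i[\chi]_j.\tag{5.2}$$
Indeed, first apply $\phi$ as a map from its $i$ input legs, and then apply $\chi$ as a map to its $j$ output legs. This is the merging estimate of [DNY].

**Lemma 5.1.** *A normal-ordered quartic monomial $B$ with kernel $\phi$ satisfies*
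$$\|B\|_{(n)}\lesssim[\phi]_0\,n^{1/2}+[\phi]_2\,n+[\phi]_1\,n^2 .$$

*Proof.* For one or three creation operators, use (5.1).

For two, $B$ acts as $\sum_{i\ne j}\phi_{ij}$. If $i,j,k$ are distinct, (5.2) bounds both $\|\phi_{ij}^*\phi_{ik}\|$ and $\|\phi_{ij}\phi_{ik}^*\|$ by $[\phi]_1^2$. The Cotlar–Stein lemma gives $\|\sum_j\phi_{ij}\|\le[\phi]_2+n[\phi]_1$. Hence
$$\|B\|_{(n)}\le n[\phi]_2+n^2[\phi]_1.\tag{5.3}$$

Finally, let $B$ consist of four annihilation operators. By Wick's theorem, $BB^*-B^*B$ is a sum of terms with one to four contractions. Estimate the double contractions by (5.2) and (5.3), and the others by (5.1) and (5.2). This gives
$$\|BB^*-B^*B\|_{(n)}\lesssim[\phi]_0^2+n[\phi]_2^2+n^3[\phi]_1^2 .$$
Put $\beta_n=\|B^*\|_{(n)}^2=\|B\|_{(n+4)}^2$, with $\beta_n=0$ for $n\le0$. The same expression bounds $\beta_n-\beta_{n-4}$. Summing proves the claim for $B$ and $B^*$. ∎

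For a one- or two-body operator $Q$, write $Q^t$ for $U_t^*QU_t$ or $(U_t^*)^{\otimes2}QU_t^{\otimes2}$. From now on, elements of $\mathcal S$ may be matrix-valued. Fix $r=\hbar^{5/2}$.

**Definition.** A *collision kernel* is a family $\phi_t=(Q_t)^t$, where $Q_t$ is a sum of a bounded number of operators
$$Q=(N\hbar)^{-1}(B\otimes B')\,[V_r(x_1-x_2),A\otimes1]\,(C\otimes C').\tag{5.4}$$
Here $A\in\mathcal S$. Each of $B,B',C,C'$ is a constant matrix or belongs to $\mathcal S$, and at least one of $B',C'$ belongs to $\mathcal S$. All factors depend continuously on $t$.

This class is closed under adjoints and under multiplication by constant matrices on any leg.

**Lemma 5.2.** *Let $\phi,\phi'$ be collision kernels.*

1. $[\phi_t]_0\lesssim\hbar^{-1/2}$, $[\phi_t]_1\lesssim\hbar$ *and* $[\phi_t]_2\lesssim1$.
2. *If $\pi,\pi'$ are permutations of the two particles and $|t-s|\le\tau_0$, then*
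$$|\operatorname{tr}(\phi_t\,\pi\,\phi_s'\,\pi')|\lesssim(\hbar+|t-s|)^{-1}.$$
3. *Let $\chi_t=\int_{t_0}^t\phi_s\,ds$ with $0\le t-t_0\le\tau\le\tau_0$, and let $\hat\chi_t$ be the kernel of $U_t^{\otimes2}\chi_t(U_t^*)^{\otimes2}$. Then*
$$[\chi_t]_0^2\lesssim\tau\ell,\qquad[\chi_t]_1\lesssim\tau\hbar,\qquad[\chi_t]_2\lesssim\tau,\qquad\|\hbar\nabla\hat\chi_t\|_{L^2}\lesssim\hbar^{-3/4}.$$

*Proof.* (1) Bounded operators acting on single legs change these norms by at most bounded factors. So it suffices to treat $Q=(N\hbar)^{-1}[V_r,A_1]C_2'$ with $C'\in\mathcal S$.

Put $K(x)=|x|^{-1}(|x|+\hbar)^{-1}$. Then $\|K\|_{L^2}^2=4\pi/\hbar$, and (2.2) gives
$$\hbar^{-1}|V_r(x)-V_r(y)|\lesssim\langle(x-y)/\hbar\rangle\,(K(x)+K(y)).\tag{5.5}$$
With $k(x,y)=\hbar^{-3}\langle x\rangle^{-4}\langle y\rangle^{-4}\langle(x-y)/\hbar\rangle^{-4}$, it follows that
$$|Q(x_1,x_2;y_1,y_2)|\lesssim N^{-1}\big(K(x_1-x_2)+K(y_1-x_2)\big)k(x_1,y_1)k(x_2,y_2).$$
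The $L^2$ norm of the right side in $(x_2,y_2)$ is $\lesssim\hbar\,k(x_1,y_1)$. The same holds with the particles exchanged. Thus $[Q]_0\lesssim\hbar N^{1/2}$.

By Schur's test, every flattening that separates $x_1$ from $y_1$, or $x_2$ from $y_2$, has norm $O(\hbar)$. The remaining flattening is $(x_1,y_1\,|\,x_2,y_2)$. Apply Cauchy–Schwarz in the two variables that do not occur in $K$. This bounds its norm by a constant times that of the bounded operator with kernel $\langle x\rangle^{-4}|x-y|^{-2}\langle y\rangle^{-4}$.

(2) Put $\tau=|t-s|$. For $\tau\le\hbar$, use (1) and Cauchy–Schwarz. Otherwise write $A=A'J$ with $A'\in\mathcal S$, so that
$$[V_r,A]=[V_r,A']J+A'[V_r,J].$$
After taking matrix entries, each term (5.4) becomes a sum of terms $(B\otimes B')Q^\circ(C\otimes C')$ with outer factors in $\{1,J\}\cup\mathcal S$. Each particle now has an outer factor different from $1$, and particle 2 has one in $\mathcal S$. By (5.5),
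$$|Q^\circ|\lesssim N^{-1}\big(|x_1-x_2|^{-2}+|y_1-x_2|^{-2}\big)\,\hbar^{-3}\Big\langle\frac{x_1-y_1}\hbar\Big\rangle^{-20}\delta(x_2-y_2).$$

The trace is an integral of two such middle factors against four kernels of the type in Lemma 4.1. Each of these kernels joins a particle of $\phi_t$ to a particle of $\phi_s'$. Every particle meets a kernel that carries the decay factor $\langle\,\cdot/\tau\rangle^{-4}$. A bipartite graph on $2+2$ vertices with no isolated vertex has a perfect matching. We keep the two decay factors of such a matching, and one spatial weight.

Integrate out the differences $x_1-y_1$ in both middle factors, using Peetre's inequality and $\hbar\le\tau$. Up to a constant, the trace is bounded by
$$\frac{1}{N^2(\hbar\tau)^6}\int\frac{\langle y\rangle^{-4}\langle(x-x')/\tau\rangle^{-4}\langle(y-y')/\tau\rangle^{-4}}{|x-y|^2\,|x'-y'|^2}\,dx\,dy\,dx'\,dy' .$$
Since $\int|u|^{-2}|u-d|^{-2}du=C/|d|$, this is $O(1/\tau)$.

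(3) The first three bounds follow by integrating (1) and (2). For the last, by adjoints it suffices to bound $\|p_j^t\chi_t\|_2$ for $j=1,2$. The force is bounded, so $\|p^t-p^s\|\lesssim1$. In Hilbert–Schmidt norm, therefore,
$$p_j^t\chi_t=\int_{t_0}^t(p_jQ_s)^s\,ds+O(\hbar^{-1/2}).$$
In (5.4), move $p_j$ to the right until a factor in $\mathcal S$ absorbs it. This produces a collision kernel and terms
$$N^{-1}(B\otimes B')\,\nabla V_r(x_1-x_2)\,(C\otimes C'),$$
in which each particle has a factor in $\mathcal S$.

Such a term has Hilbert–Schmidt norm $\lesssim\|\nabla V_r\|_{L^2}\lesssim\hbar^{-5/4}$. For time differences at least $\hbar$, the proof of (2) applies to it, because $|\nabla V_r|\lesssim|x|^{-2}$. Its time integral therefore has squared norm $\lesssim\hbar\cdot\hbar^{-5/2}+\ell\lesssim\hbar^{-3/2}$. ∎

## 6. The number of excitations

### Purification

Put $\psi=(a_1,a_2^*)$, $\sigma=\operatorname{diag}(1,-1)$ and $\mathsf e=\operatorname{diag}(1,0)$. For one- and two-body operators, define
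$$\mathbb W(B)=\int B(x;y):\psi^*(x)\psi(y):,$$
$$\mathbb W(Q)=\frac12\int Q(x_1,x_2;y_1,y_2):\psi^*(x_1)\psi^*(x_2)\psi(y_2)\psi(y_1):.$$
Matrix indices are summed, and normal ordering refers to $\Omega$. The Hamiltonian of the first species minus that of the second is
$$\mathbb L=\mathbb W(p^2/2)+N^{-1}\mathbb W(V_{12}\sigma_2),$$
where subscripts on operators indicate the particle.

Let
$$O_t=U_t\begin{pmatrix}\mathsf c&\mathsf s\\-\mathsf s&\mathsf c\end{pmatrix}U_t^*.$$
This operator is unitary, and $O_t-1\in\mathcal S$. By the Shale–Stinespring theorem there is a unitary $\mathcal R$ with $\mathcal R^*\psi\mathcal R=O_0\psi$. The state $\mathcal R\Omega$, restricted to the first species, is $\Gamma_0$; this is the Araki–Wyss construction. Hence $e^{-it\mathbb L/\hbar}\mathcal R\Omega$ restricts to $\Gamma_t$.

Let $\mathbb U_t$ be the propagator of $\mathbb W(h_t)/\hbar$. It commutes with $\mathcal N$ and satisfies $\mathbb U_t^*\psi\mathbb U_t=U_t\psi$. Define
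$$\Psi_t=\mathcal R^*\mathbb U_t^*e^{-it\mathbb L/\hbar}\mathcal R\Omega .$$

Conjugation by $\mathbb U_t\mathcal R$ sends $\psi$ to $O_tU_t\psi$. Restoring normal order produces contractions whose diagonal blocks are $\omega_t$ and $-\omega_t$. Only these blocks enter, since the two species do not interact. Their interactions have opposite signs, so both components acquire the same mean field $F(\omega_t)$. Thus $i\partial_t\Psi_t=\mathcal L_t\Psi_t$, where, up to a real scalar that we drop,
$$\mathcal L_t=\hbar^{-1}\mathbb W\big((O_t^*Z_tO_t)^t\big)+\mathcal Q_t(V_{12}\sigma_2),\qquad \mathcal Q_t(Q):=\frac1{N\hbar}\mathbb W\big(((O_t^*)^{\otimes2}Q\,O_t^{\otimes2})^t\big).$$

Consider operators $B$ that change $\mathcal N$ by a bounded amount. We call $B$

- *small* if $\|B\|_{(n)}\lesssim\hbar^{1/4}n^2$;
- *tame* if $\|B\|_{(n)}\lesssim\ell+n+\hbar^{1/5}n^4$.

**Lemma 6.1.** *There is a self-adjoint collision kernel $\phi$ such that*
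$$\mathcal L_t=\mathbb W(\phi_t)+\mathcal D_t+\text{small},\qquad\mathcal D_t=(N\hbar)^{-1}\mathbb W((V_{12}\sigma_2)^t).$$
*The operator $\mathcal D_t$ commutes with $\mathcal N$. Moreover, for $A=A(t)\in\mathcal S$ continuous in $t$, there is a collision kernel $\phi'$ with $\mathcal Q_t([V_{12},A_1]\mathsf e_1\mathsf e_2)=\mathbb W(\phi_t')+\text{small}$.*

*Proof.* We have $O^*ZO=Z+O^*[Z,O]$. By (4.2), the first term is diagonal with norm $O(\hbar^2)$. The second lies in $\hbar^3\mathcal S$, so its Hilbert–Schmidt norm is $O(\hbar^{3/2})$. Hence the quadratic part of $\mathcal L_t$ is small.

Let $\mathsf d_j$ denote conjugation by $O_t$ on particle $j$, minus the identity. For $Q=(N\hbar)^{-1}V_{12}\sigma_2$, expand $(1+\mathsf d_1)(1+\mathsf d_2)Q$.

The term $Q$ gives $\mathcal D_t$.

The term $\mathsf d_1Q$ is diagonal in the position $y$ and the species $i$ of particle 2. By Lemma 2.1(2), its values $B_{y,i}$ satisfy $\|B_{y,i}\|_2\lesssim\hbar^{1/2}$. Therefore
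$$\mathbb W(\mathsf d_1Q)=\tfrac12\sum_i\pm\int a_i^*(y)\mathbb W(B_{y,i})a_i(y)\,dy$$
is small. The same argument applies to $\mathsf d_2Q$.

In $\mathsf d_1\mathsf d_2Q$, both particles carry a factor in $\mathcal S$. Replacing $V$ by $V_r$ therefore costs $\lesssim\hbar^{-1}\|V-V_r\|_{L^2}\lesssim\hbar^{1/4}$ in Hilbert–Schmidt norm, which gives a small operator. What remains is a collision kernel, because on particle 1 we have $\mathsf d_1V_r=O^*[V_r,O-1]$.

For $Q=(N\hbar)^{-1}[V_{12},A_1]\mathsf e_1\mathsf e_2$, apply the last two arguments to $(1+\mathsf d_1)Q$ and $(1+\mathsf d_1)\mathsf d_2Q$, respectively. ∎

**Lemma 6.2.** *Let $\chi_t$ be the time integral of any collision kernel, as in Lemma 5.2(3). Then*
$$\|\mathbb W(\chi_t)\|_{(n)}\lesssim\tau^{1/2}(\ell+n+\hbar n^2),$$
*and $[\mathcal L_t,\mathbb W(\chi_t)]$ is tame.*

*Proof.* The first claim follows from Lemmas 5.1 and 5.2. It also shows that the commutator of $\mathbb W(\chi_t)$ with a small operator is tame.

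Expand $[\mathbb W(\phi_t),\mathbb W(\chi_t)]$ by Wick's theorem. The uncontracted terms cancel. We estimate the others using (5.2).

- With one or three contractions, the kernel has $L^2$ norm at most $[\phi]_1[\chi]_0\lesssim\hbar\ell^{1/2}$. Use (5.1).
- With two contractions, the kernel has $[\cdot]_0\lesssim\ell^{1/2}$, $[\cdot]_1\lesssim\hbar$ and $[\cdot]_2\lesssim1$. Use Lemma 5.1.
- Full contractions pair each $\psi$ with a $\psi^*$ and insert $\mathsf e$ or $1-\mathsf e$. They are therefore time integrals of the traces in Lemma 5.2(2), and are $O(\ell)$.

All these terms are tame.

It remains to treat $\mathcal D_t$. After conjugation by $\mathbb U_t$, it becomes multiplication by $(N\hbar)^{-1}\sum_{i<j}\epsilon_{ij}V(x_i-x_j)$, where $\epsilon_{ij}\in\{0,\pm1\}$ depends on the species. At the same time $\mathbb W(\chi_t)$ becomes $\mathbb W(\hat\chi_t)$.

In the commutator, interactions between two spectator particles cancel. Each of the remaining $O(n)$ potentials involves a leg of $\hat\chi_t$. Fix the spectators and apply Hardy's inequality in that leg. As in (5.1), this gives
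$$\|[\mathcal D_t,\mathbb W(\chi_t)]\|_{(n)}\lesssim(N\hbar)^{-1}n^3\|\nabla\hat\chi_t\|_{L^2}\lesssim\hbar^{1/4}n^3.\qquad∎$$

**Proposition 6.3.** *Put $\Lambda=\mathcal N+\ell$. For every $k\in\mathbb N$, every collision kernel $\phi'$ and all $t\le T$,*
$$\|\Lambda^k\Psi_t\|\le C_k\ell^k,\qquad\Big|\int_0^t\langle\Psi_s,\mathbb W(\phi_s')\Psi_s\rangle\,ds\Big|\lesssim\ell .$$

*Proof.* **Step 1: a rough bound and regularization.** The operators $\mathcal R^*\mathcal N\mathcal R$ and $\mathcal R\mathcal N\mathcal R^*$ are quadratic. They satisfy $\|\cdot\|_{(n)}\lesssim n+N$, because $\|O_0-1\|_1\lesssim N$. So $\mathcal R$ and $\mathcal R^*$ are uniformly bounded in each norm $\|(\mathcal N+N)^k\cdot\|$. Since $\mathbb L$ and $\mathbb U_t$ conserve $\mathcal N$,
$$\|\Lambda^k\Psi_t\|\le C_kN^k.\tag{6.1}$$

To justify the differentiations below, first replace $V$ in $\mathbb L$ by $V_\epsilon$, with $\epsilon\le\hbar^3$. Then $\mathcal L_t$ is bounded on each particle-number sector. All estimates above hold uniformly in $\epsilon$. In particular, $Z_t\in\hbar^2\mathcal B$ still holds, because $\|V-V_\epsilon\|_{L^1}\lesssim\epsilon^2$ and $|\hbar V_\epsilon(\hbar\eta)|\lesssim|\eta|^{-1}$. As $\epsilon\to0$ at fixed $N$, the evolutions converge strongly. By (6.1), both conclusions pass to the limit.

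**Step 2: a modified number operator.** Write $\mathsf DB=\partial_tB+i[\mathcal L_t,B]$. Since $\mathcal N=\mathbb W(\sigma)$, Lemma 6.1 gives
$$\mathsf D\Lambda=\mathbb W(\phi_t^\sharp)+\text{small},\qquad\phi^\sharp=i[\phi,\sigma_1+\sigma_2].$$
Here $\phi^\sharp$ is a self-adjoint collision kernel. Put $M=\hbar^{-1/30}$ and $\Pi=1(\mathcal N\le M^2)$. On an interval $[t_0,t_0+\tau]$, define
$$\tilde\Lambda=\Lambda-\Pi\,\mathbb W\Big(\int_{t_0}^t\phi_s^\sharp\,ds\Big)\Pi .$$

By Lemma 6.2, $\|\Lambda^j(\tilde\Lambda-\Lambda)\Lambda^{-j-1}\|\le C_j\tau^{1/2}$ for every real $j$. Choose $\tau$ small, depending on $k$ but not on $N$. Then $\tilde\Lambda\ge\Lambda/2$, and
$$\|\tilde\Lambda^j\Psi\|\asymp\|\Lambda^j\Psi\|\qquad(j=0,\dots,k+38).\tag{6.2}$$

Write $\mathsf D\tilde\Lambda=G_1+G_2$, where $G_1=(\mathsf D\tilde\Lambda)1(\mathcal N\le M^2/2)$. In $G_1$ the projections $\Pi$ have no effect, so $\mathbb W(\phi^\sharp)$ cancels. By Lemma 6.2, $G_1$ is tame. Since $\hbar^{1/5}M^6=1$, it follows that $\|G_1\|_{(n)}\lesssim n+\ell$. Hence
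$$\|\tilde\Lambda^jG_1\tilde\Lambda^{-j-1}\|\lesssim1\qquad(j=-1,\dots,k).\tag{6.3}$$

The operator $G_2$ is supported on both sides in $\mathcal N\ge M^2/4$. Because $\mathcal D_t$ commutes with $\Pi$, the preceding estimates give the crude bound $\|G_2\|_{(n)}\lesssim\hbar^{-1}n^4$.

**Step 3: truncated moments.** Put $\Xi=\tilde\Lambda/M$ and $Y=1-e^{-\Xi}$. Duhamel's formula gives
$$\mathsf DY=I_1+I_2,\qquad I_i=M^{-1}\int_0^1e^{-u\Xi}G_ie^{-(1-u)\Xi}\,du .$$

One of $u$ and $1-u$ is at least $1/2$. Using (6.2) with $j=k+38$ on that side gives
$$\|I_2\|\lesssim\hbar^{-1}M^{2(4-j)}M^j=M^{-k}.$$

We claim that $\|Y^jI_1Y^{-j-1}\|\lesssim1$ for $0\le j<k$. The integrand equals
$$\big(Y^j\Xi^{-j}e^{-u\Xi}\big)\big(\tilde\Lambda^jG_1\tilde\Lambda^{-j-1}\big)\big(\Xi^{j+1}Y^{-j-1}e^{-(1-u)\Xi}\big).$$
This is bounded if $u\le1/2$, and for every $u$ on the spectral subspace $\Xi\le1$. In the remaining case $Y^{-1}$ is bounded, and so is $M^{-1}e^{-u\Xi}G_1=\Xi e^{-u\Xi}\tilde\Lambda^{-1}G_1$, by (6.3). This proves the claim.

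The Leibniz rule now gives
$$\tfrac d{dt}\|Y^k\Psi_t\|\le\|\mathsf D(Y^k)\Psi_t\|\lesssim\|Y^k\Psi_t\|+M^{-k}.$$
By the spectral theorem and (6.2),
$$\|Y^k\Psi\|\asymp\inf_{\Psi=\Psi'+\Psi''}\big(\|\Psi'\|+\|\Xi^k\Psi''\|\big)\asymp\|\min(1,\Lambda/M)^k\Psi\| .$$
The last norm does not depend on the interval. Starting from $\Psi_0=\Omega$ and iterating over $O(T/\tau)$ intervals, we obtain
$$\|\min(M,\Lambda)^k\Psi_t\|\le C_k\ell^k\qquad\text{for every }k.$$
In particular, $\|1(\Lambda>M)\Psi_t\|$ decays faster than any power of $N$. By Cauchy–Schwarz and (6.1), so does $\|\Lambda^k1(\Lambda>M)\Psi_t\|$. This proves the first bound.

**Step 4: time integrals.** Tame operators now have expectation $O(\ell)$ in $\Psi_t$. On each interval of length at most $\tau_0$, put $\chi_t=\int_{t_0}^t\phi_s'\,ds$ and write
$$\mathbb W(\phi_t')=\mathsf D\mathbb W(\chi_t)-i[\mathcal L_t,\mathbb W(\chi_t)].$$
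Take expectations, integrate, and apply Lemma 6.2. ∎

## 7. Proof of Theorem 2

**Strong norms.** Put $\mathsf s_t=U_t\mathsf sU_t^*$ and $\mathsf c_t=U_t\mathsf cU_t^*$. For bounded self-adjoint $B$,
$$\operatorname{tr}B(\gamma_t-\omega_t)=\langle\Psi_t,\mathbb W(\hat B^t)\Psi_t\rangle,\qquad \hat B=\begin{pmatrix}\mathsf c_tB\mathsf c_t&\mathsf c_tB\mathsf s_t\\ \mathsf s_tB\mathsf c_t&\mathsf s_tB\mathsf s_t\end{pmatrix}.$$
A normal-ordered fermionic quadratic monomial is bounded by a constant times the $L^2$ norm of its kernel times $(\mathcal N+1)^{1/2}$ [BPS]. The diagonal blocks are also bounded by $\|B\|\mathcal N$. Proposition 6.3 therefore gives
$$|\operatorname{tr}B(\gamma_t-\omega_t)|\lesssim\min\big(\ell^{1/2}\|B\|_2,\ \ell\|B\|+\ell^{1/2}\|B\mathsf s_t\|_2\big).\tag{7.1}$$
Thus $\|\gamma_t-\omega_t\|_2\lesssim\ell^{1/2}$ and $\|\gamma_t-\omega_t\|_1\lesssim(N\ell)^{1/2}$. With (4.2) and Lemma 4.2, this proves (1.2). It also shows that $\delta_t:=\gamma_t-\varpi_t$ satisfies $\|\delta_t\|_1\lesssim(N\ell)^{1/2}$.

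**Observables.** Let
$$e(t)=\sup_{\|a\|_{C^m}\le1}|\operatorname{tr}\operatorname{Op}(a)\delta_t|,$$
with $a$ real. By (A), $e(0)\lesssim1$. We will show that $e(t)\lesssim\ell$.

Choose $\zeta\in C_c^\infty$ equal to one near the supports of $f,\tilde f,f^{\rm sc},f^{\rm ex}$ on $[0,T]$. For $B=\operatorname{Op}((1-\zeta)a)$, both $B\omega_t$ and $B\varpi_t$ lie in $\hbar^3\mathcal S$. Hence $\|B\mathsf s_t\|_2^2=\operatorname{tr}B\omega_tB\lesssim1$, and (7.1) gives $|\operatorname{tr}B\delta_t|\lesssim\ell$.

For the remaining part, solve
$$\partial_sa_s+v\cdot\nabla_xa_s+E_f\cdot\nabla_va_s=0,\qquad a_t=\zeta a .$$
The functions $a_s$ have uniformly bounded supports and $C^m$ norms. Put $A=\operatorname{Op}(a_s)$ and $A^\flat=\partial_sA+\frac i\hbar[p^2/2,A]$. Let $\mathfrak b$ be the symmetric bilinear form with
$$\mathfrak b(\alpha,\alpha)=\tfrac i\hbar\operatorname{tr}([F(\alpha),A]\alpha).$$

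The Heisenberg equation and Wick's theorem give the exact identity
$$\tfrac d{ds}\operatorname{tr}A\gamma=\operatorname{tr}A^\flat\gamma+\mathfrak b(\omega,\omega)+2\mathfrak b(\omega,\gamma-\omega)+q_s,$$
where
$$q_s=2i\big\langle\Psi_s,\mathcal Q_s([V_{12},A_1]\mathsf e_1\mathsf e_2)\Psi_s\big\rangle .$$
By Lemma 6.1 and Proposition 6.3, $|\int_0^tq_s\,ds|\lesssim\ell$.

On the other hand, (4.1) gives
$$\tfrac d{ds}\operatorname{tr}A\varpi=\operatorname{tr}A^\flat\varpi+\mathfrak b(\varpi,\varpi)+O(N\hbar^4),$$
and (4.2) gives $\mathfrak b(\varpi-\omega,\varpi-\omega)=O(N\hbar^4)$. Subtract the two equations and use $\operatorname{tr}F(\alpha)\beta=\operatorname{tr}\alpha F(\beta)$. The result is
$$\tfrac d{ds}\operatorname{tr}A\delta=\operatorname{tr}\Big(\partial_sA+\tfrac i\hbar[h_s+Z_s,A]+F\big(\tfrac i\hbar[A,\omega]\big)\Big)\delta+q_s+O(\hbar).$$

By the transport equation for $a_s$, (2.1) and (4.2), the operator in parentheses equals $\varphi_s(x)+O(\hbar^2)$ in operator norm, where
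$$\varphi_s=V*\int\{a_s,f_s\}\,dv .$$
The remainder contributes $O(\hbar^2(N\ell)^{1/2})=O(1)$. Since $V$ and $\nabla V$ lie in $L^1+L^\infty$, convolution with $V$ regains the derivative lost in the Poisson bracket. Thus $\|\varphi_s\|_{C^m}\lesssim1$, and we conclude that
$$e(t)\lesssim\ell+\int_0^te(s)\,ds .$$

Gronwall's inequality gives $e(t)\lesssim\ell$, which is the first line of (1.3). Lemma 4.2 then gives (1.1) and the second line of (1.3). ∎
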